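# Large $(2a+1)$-connected graphs contain $K_{a,k}$ minors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for all $a$ and $k$, every sufficiently large $(2a+1)$-connected graph has a $K_{a,k}$ minor. This settles a conjecture of Böhme, Kawarabayashi, Maharry and Mohar. The connectivity bound is best possible for every $a$.

## 1. Introduction

Böhme, Kawarabayashi, Maharry and Mohar [1] conjectured the following statement (see also [13]).

**Theorem 1.** *For all positive integers $a,k$ there is an $N$ such that every $(2a+1)$-connected graph with at least $N$ vertices has a $K_{a,k}$ minor.*

**Previous results.** Böhme, Maharry and Mohar [3] showed that, for graphs of bounded treewidth, a connectivity depending only on $a$ suffices. The best general result, from [1] with a correction in [10], requires connectivity $3a+2$ and minimum degree $\frac{31}{2}(a+1)-3$. The case $a=2$ of Theorem 1 is due to Ding [6] (see also [4]), and the case $a=3$ is in the preprint [2]. To my knowledge every case $a\ge4$ was open, even for bounded treewidth. Related theorems on $K_t$ minors in large $t$-connected graphs were announced by Norin and Thomas, and are proved for $t=6$ in [11] and for $t=7$ in [8].

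**Sharpness.** It is known that $2a$ does not suffice [3]. Take a long cyclic sequence of copies of $K_a$, called layers, and join consecutive layers completely. This graph is $2a$-connected. Let $A_1,\dots,A_a$ be the branch sets on one side of a $K_{a,k}$ minor, and let $B$ be one on the other side. A layer meeting $B$ misses some $A_i$, so $B$ meets a layer bordering the arc of layers occupied by $A_i$. Hence $k\le 2a^2$.

**Method.** Elbracht, Kneip and Teegen [7] characterise large agile sets by following two paths through a long sequence of segments. A segment may let the paths swap, or it may have a spare connected piece adjacent to both. Repeated spare pieces give $K_{2,k}$, and repeated swaps give the strip that underlies the example above for $a=2$.

We extend this alternative to any number of paths. Paths that can swap become twins in an auxiliary graph, and between non-twins the two paths theorem forces planarity. The resulting Theorem 2 rules out a single segment that is highly connected but provides no spare piece adjacent to $a$ paths. The auxiliary graph and its invariance under rerouting come from [3, 9, 11]. We also use Tutte's device of rerouting paths to maximise a component of their complement [17].

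**Conventions.** Graphs are finite and simple. For a vertex set $X$, its set of neighbours $N(X)$ is disjoint from $X$, and $N[X]=X\cup N(X)$. "Has three neighbours" means at least three. Besides standard facts, we use a structure theorem stated in Section 8 and the following result.

**Two paths theorem** [15, 16]. *Let $s_1,t_1,s_2,t_2$ be distinct vertices of a graph with no pair of disjoint $s_1$–$t_2$ and $s_2$–$t_1$ paths. Then there are pairwise disjoint, pairwise non-adjacent sets $B$, avoiding these four vertices and satisfying $|N(B)|\le3$, such that deleting every $B$ and making every $N(B)$ complete gives a planar graph.*

## 2. Boxes

A *box* is a graph $H$ with finitely many disjoint sets $T_i$, each consisting of at most two *terminals*. Some indices are *active*, and for these $T_i=\{s_i,t_i\}$ with $s_i\ne t_i$. The others are *passive*. The non-terminals form the *interior* $I$.

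A *routing* consists of disjoint paths $P_i$, one for each active $i$, where $P_i$ runs from $s_i$ to some $t_{\pi(i)}$ and has its inner vertices in $I$. For passive $i$ put $P_i=T_i$ and $\pi(i)=i$. We call $P_i$ *lane* $i$, and order each active lane from its first vertex to its last.

Vertices on no lane are *free*. A *link* is a path whose inner vertices are free. A *leg* from $v$ to a lane is a possibly trivial path starting at $v$, whose last vertex is on that lane and whose other vertices are free.

A box is *tame* if it has a routing and there is a graph $\Gamma$ on its indices such that:

- **(B1)** Every active index has degree at most $a-1$ in $\Gamma$.
- **(B2)** For every routing, $\pi$ is an automorphism of $\Gamma$, and distinct lanes joined by a link are adjacent in $\Gamma$.
- **(B3)** For every routing, every connected set of free vertices has neighbours on at most $a-1$ lanes.
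- **(B4)** Every nonempty $X\subseteq I$ has at least $2a+1$ neighbours.

**Theorem 2.** *Every tame box has empty interior.*

In Sections 2–6, $H$ is a counterexample with $|I|$ minimum and, subject to this, with as few active indices as possible.

Given a routing and $X\subseteq I$, a *labelling* assigns to each $z\in N(X)$ a lane to which $z$ has a leg avoiding $X$. In particular, a vertex on a lane is labelled by that lane. A nonempty $X$ is *closed* if some labelling uses each index at most twice.

**(M)** *If $X$ is closed, then $X=I$ and every active lane meets $X$.*

Indeed, a lane meeting $X$ contains both vertices with its label, and it meets $N[X]$ in the subpath between them. So $H[N[X]]$ is a box whose terminal sets are the label classes and whose active lanes are those meeting $X$. Its routings extend to routings of $H$. A link or connected free set reaching a passive terminal extends along a leg to the corresponding lane. Hence this box is tame with the same $\Gamma$, and minimality gives (M).

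## 3. Tools

### Twins and rotations

If $P,P'$ are routings and each $P'_i$ ends where $P_{\sigma(i)}$ ends, then $\sigma$ is an automorphism of $\Gamma$.

In particular, let $i_1,\dots,i_r$ be distinct active lanes, with $r\ge2$ and vertices $p_h<p'_h$ on lane $i_h$. Suppose there are disjoint links from $p_h$ to $p'_{h+1}$, with subscripts modulo $r$. Then the cyclic permutation $(i_1\cdots i_r)$ is an automorphism. We call this configuration a *rotation*.

Active indices are *twins* if their closed neighbourhoods in $\Gamma$ are equal. Transposing two twins is an automorphism. The automorphisms arising from routings therefore satisfy the following.

- **(T1)** An automorphism that maps some member of a twin class into that class preserves the class.
- **(T2)** Let $A$ be a nonempty set of pairwise twins, and let $j\notin A$ be adjacent to them. If an automorphism moves $j$ and fixes everything outside $A\cup\{j\}$, then $j$ is their twin.

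**Lemma 3.** *Let $F$ be a strongly connected digraph on some active indices. Suppose its arcs are edges of $\Gamma$ and its directed cycles, read as permutations, are automorphisms. If $F$ is not a directed cycle, then its vertices are pairwise twins.*

*Proof.* A *module* of $\Gamma$ is a set to which every outside vertex is either complete or anticomplete. The vertex set of each directed cycle of $F$ is a module. Intersections of modules are modules, as are differences of properly overlapping modules.

Assume $|F|\ge2$. Take a directed cycle $M$ and a directed ear on it. The ear and a segment $S$ of $M$ form another directed cycle $M'$. If $|M|=2$, then $M$ consists of twins. Otherwise one of the two cycles has a proper segment of size at least two that is a module. This segment is $S$ if one vertex set contains the other, and is $S$ or $M\setminus S$ if not. Intersecting it with its rotated copies gives a module of two consecutive vertices. These are twins, so by (T1) that whole cycle consists of twins.

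Now let $K$ be a maximal strongly connected set of twins containing such a cycle. If $K\ne V(F)$, take a directed ear through a vertex outside $K$ and close it by a shortest path in $K$. The resulting cycle either has an arc in $K$ or fixes a member of $K$. By (T1) it consists of twins, contradicting maximality. ∎

### Residual digraphs

A *part* is a subgraph of $H$ induced by some free vertices and by nontrivial subpaths of some distinct active lanes. To *reroute* the part is to replace these subpaths by any disjoint paths in the part from the set of their first vertices to the set of their last vertices.

The *residual digraph* of a part has nodes $v^-,v^+$ for each vertex $v$. We omit $v^-$ for first vertices and $v^+$ for last vertices. Its arcs, whenever their ends exist, are:

- $u^+\to v^-$ if $uv$ is an edge;
- $v^-\to u^+$ if $u$ immediately precedes $v$ on a lane;
- $v^+\to v^-$ for every $v$;
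- $v^-\to v^+$ if $v$ is free.

This is the usual residual network for unit vertex capacities, with extra arcs $v^+\to v^-$ at free vertices that no augmenting path uses. Standard flow theory gives the following.

**(R1)** Rerouting does not change reachability. Augmenting along a directed cycle reroutes the part and frees each lane vertex $v$ whose arc $v^+\to v^-$ is used. Augmenting along a path from $u^-$ to $w^+$ gives disjoint paths from the first vertices and $u$ to the last vertices and $w$.

Suppose a set $\mathcal K$ of nodes contains every walk between two of its members. Put $X(\mathcal K)=\{v:v^-,v^+\in\mathcal K\}$.

**(R2)** Within the part, $X(\mathcal K)$ has no free neighbour and at most two neighbours on each lane.

Indeed, both nodes of a free neighbour would lie on a walk between nodes of $\mathcal K$. If $w_1<w_2<w_3$ were neighbours on a lane, the backward walk from $w_3^-$ to $w_1^+$ would show the same for $w_2$.

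The *cell* of a free vertex is $X(\mathcal K)$, where $\mathcal K$ is its strong component. By (R1), each vertex of a cell is free in some rerouting.

A part is *vital* if no rerouting has a free vertex. In a vital part, let the *height* $h$ of a node be the number of nodes it reaches. Arcs do not increase height. Also $h(v^+)>h(v^-)$, and $h(u^+)=h(v^-)$ when $u$ immediately precedes $v$.

The *window* of an inner vertex $v$ of a vital part is $X(\mathcal K)$, where $\mathcal K$ consists of the nodes on walks from $v^+$ to $v^-$. It contains the windows of all its members. By heights, it contains no other vertex of the lane of $v$.

In a vital part, a path from $w^-$ to $x^+$ can be shortened to visit each lane only once: go straight backwards from its first node on a lane to its last node on that lane. This gives distinct lanes $l_1,\dots,l_r$, with vertices $p_i<p'_i$ on lane $l_i$, such that
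$$p'_1=w,\qquad p_r=x,\qquad p_ip'_{i+1}\in E(H)\quad(i<r).$$
We call this a *shift* from $w$ to $x$.

Let $V$ be a vital part and $Y$ a connected free set. The *shadow* $Y^*$ is the set of lane vertices in the cell of $Y$ in $H[V\cup Y]$. By (R2), it is nonempty if $Y$ has three neighbours on a lane of $V$. For each $x\in Y^*$ there is a shift from a neighbour of $Y$ to $x$, and one from $x$ to a neighbour of $Y$. Choosing the appropriate direction gives:

**(R3)** Suppose $x\in Y^*$ has a neighbour $p$, and there are disjoint legs from $Y$ and from $p$ to a lane $i$ that is active and outside $V$, the second leg avoiding $Y$. Then $i$ and the lanes of one of these shifts form a rotation.

### Light sets

Let $D$ be a connected free set and $J$ a set of active indices. A set $Y\subseteq D$ is *$J$-light* if, for each $i\in J$, there are no two disjoint $Y$–$P_i$ paths in $H[D\cup P_i]$.

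**Lemma 4.** *Let $Y$ be a maximal connected $J$-light subset of $D$. For each $i\in J$ whose lane has a neighbour in $D$, let $z_i$ be a vertex meeting all $Y$–$P_i$ paths in $H[D\cup P_i]$.*

1. *For each $p\in D\setminus Y$ there are disjoint legs from $Y$ and from $p$ to one lane in $J$, the second avoiding $Y$.*
2. *Every edge from $Y$ to $D\setminus Y$ has some $z_i$ as its end in $Y$. Every edge from $Y$ to $P_i$, for $i\in J$, has $z_i$ as an end. If $z_i\in Y$, it has a leg to $P_i$ avoiding $Y-z_i$.*

*Proof.* Suppose $Y+p$ is light, and let $Q$ be a $Y$–$p$ path in $D$. A single vertex separating $Y+p$ from $P_i$ also separates $Q$ from $P_i$. By Menger's theorem $Y\cup Q$ is light, contradicting maximality. This proves (1), with legs in $H[D\cup P_i]$.

If $p$ has a neighbour $y\in Y$, take the legs in (1), ending on $P_i$ say. The leg from $Y$ contains $z_i$, so the leg from $p$ does not. Hence $y=z_i$. The remaining assertions follow because every $Y$–$P_i$ path contains $z_i$. ∎

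## 4. The planar step

For a routing and a set $A$ of active indices, let $H_A$ be the part formed by the lanes in $A$ and all free vertices. Routings obtained by rerouting $H_A$ are *admissible*. Lanes outside $A$ are *fixed*.

**Lemma 5.** *Let $A$ be a nonempty set of pairwise twins with $H_A$ connected. No set $Z\subseteq I\cap V(H_A)$ has all three of the following properties.*

- **(Z1)** *$Z$ contains a free vertex and has no free neighbour. It has at most two neighbours on each lane of the twin class containing $A$.*
- **(Z2)** *No vertex of $Z$ has three neighbours on a fixed lane.*
- **(Z3)** *Suppose a connected $Y\subseteq Z$ is free in some admissible routing and has three neighbours on a fixed lane. Then, in some admissible routing in which $Y$ is free, two neighbours of $Y$ have disjoint legs avoiding $Y$ to one lane in $A$.*

*Proof.* Suppose $Z$ exists. For an admissible routing, call a nonempty $X\subseteq Z$ *half-closed* if it has a labelling such that:

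- no free vertex has a label in $A$;
- every index that is in $A$ or labels a free vertex is used at most twice.

As $H_A$ is connected, all labels lie in the common closed neighbourhood of $A$, which has size at most $a$. So (B4) and (Z1) give:

$(*)$ A half-closed set has three neighbours on a fixed lane. This lane is active, is adjacent but not twin to the members of $A$, and labels no free vertex.

The set $Z$ is half-closed. Over all admissible routings, choose a smallest half-closed set $X$ containing a free vertex, and let $j$ be given by $(*)$. Let $H_X$ be the part consisting of $X$ and its neighbours on the lanes meeting $X$. By (R2) and minimality, $X$ is a cell of $H_X$.

**Step 1: a free set next to lane $j$.** By (Z2), there are distinct $x,x'\in X$ with respective neighbours $y<y'$ on $P_j$. Augment in $H_X$ from $x^-$ to $x'^+$. If the resulting paths do not join $x$ to $x'$, combine them with $P_j$ up to $y$ and $P_j$ from $y'$ onwards. This gives a routing contradicting (T2).

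So some rerouting of $H_X$ has a connected free set $C\subseteq X$ with two neighbours on $P_j$. Choose the rerouting and $C$ so that $C$ is maximal. Then $V=H_X-C$ is vital. Otherwise a cell of $V$ would have no neighbour in $C$, by maximality, and would be a smaller choice for $X$.

**Step 2: no connected $\{j\}$-light subset of $C$ has three neighbours on a lane in $A$.** Suppose otherwise, and extend such a set to a maximal connected light set $Y$. Its shadow $Y^*$ in $V$ is nonempty.

By Lemma 4(1), (R3) and (T2), $Y^*$ has no neighbour in $C\setminus Y$. It has no neighbour $p\in P_j$ either, since $Y$ has a leg ending in $P_j-p$.

Let $z=z_j$ be as in Lemma 4. As $C$ has two neighbours on $P_j$, we have $z\notin P_j$, and then Lemma 4(2) forces $z\in Y$. Labelling $z$ by $j$ shows that $(Y\cup Y^*)-z$ is half-closed. By the minimality of $X$ it has no free vertex, so $Y=\{z\}$.

Let $X_0$ be a minimal window, in $V$, of a vertex of $Y^*$. Then $X_0\subseteq Y^*$ is half-closed and is the window of each of its members. By $(*)$ and (Z2), distinct vertices $x,x'\in X_0$ have respective neighbours $y<y'$ on a fixed lane $j'$ that is not twin to $A$. Their heights in $V$ satisfy
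$$h(x^-)=h(x'^-)<h(x^+)=h(x'^+).$$

Augment along a path from $x^-$ through $z$ to $x'^+$. Let $\mathcal L$ be the set of nodes of $V$ of height at most $h(x^-)$. The augmenting path lies in $\mathcal L$ before $z$ and outside $\mathcal L$ after $z$. Thus no arc carrying flow enters $\mathcal L$, either before or after augmentation. The resulting path from $x$ passes through $x^+\notin\mathcal L$, so it cannot reach $x'^-\in\mathcal L$. As in Step 1, this contradicts (T2) for $j'$.

**Step 3: planarity.** For $Y\subseteq C$ put
$$\omega(Y)=|\{\text{free neighbours of }Y\}|+\sum_i\min\{2,|N(Y)\cap P_i|\}.$$
Apply (B3) to $C$ together with the free vertices on the legs of its labelled neighbours. At most $a-1$ labels occur on $N(C)$, so $\omega(C)\le2a-2$.

Choose a minimal nonempty $Y\subseteq C$ with $\omega(Y)\le2a-2$. It is connected, and by (B4) it has three neighbours on some lane $l$. Single vertices are light, so by Step 2 and (Z2), no vertex of $Y$ has three neighbours on any lane.

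Two neighbours $e_1,e_2$ of $Y$ have disjoint legs avoiding $Y$ to a lane not twin to $l$, with ends in this order. If $l\in A$, this holds for lane $j$ by Step 2. If $l\notin A$, it holds for a lane in $A$ by (Z3), possibly in another routing that has the same $P_l$ and leaves $Y$ free.

Return to the current routing and put $S_1=P_l$. If $e_1$ or $e_2$ lies on a lane on which $Y$ has two neighbours, let $S_2$ be that lane; it is not twin to $l$. Otherwise let $S_2$ be an auxiliary edge $e_1e_2$. Each of $S_1,S_2$ contributes exactly $2$ to $\omega(Y)$.

Let $G_Y$ consist of $H[Y]$, the paths $S_1,S_2$, and all edges from $Y$ to these paths. It has no two disjoint paths joining the start of each $S_i$ to the end of the other. Such paths would give a routing transposing $l$ with an adjacent non-twin. Apply the two paths theorem to $G_Y$, and let $B$ be one of the resulting sets.

If $B$ meets $S_i$, then $N_{G_Y}(B)$ contains two vertices of $S_i$. Hence $Y\cup S_1\cup S_2$ contributes at most $3$ to $\omega(Y\cap B)$, and
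$$\omega(Y\cap B)\le3+(\omega(Y)-4)<\omega(Y).$$
By minimality, $Y\cap B=\varnothing$. It follows that contracting each $S_i$ in $G_Y$ to a vertex gives a planar simple graph.

Let $\lambda$ be the number of edges from $Y$ to the two contracted vertices. Euler's formula gives $e(H[Y])+\lambda\le3|Y|$. On the other hand, every vertex of $Y$ has at least $2a+1-(\omega(Y)-4)\ge7$ neighbours in $G_Y$, at most two on each $S_i$. Therefore
$$7|Y|\le2e(H[Y])+2\lambda\le6|Y|,$$
a contradiction. ∎

## 5. Twins cannot share a free vertex

A *core* consists of a routing, a set $A$ of at least two pairwise twins, and a free vertex $c$ whose strong component in the residual digraph of $H_A$ meets every lane in $A$. For example, a connected free set with two neighbours on each of two twin lanes gives a core. So does a rotation of twins that uses a free vertex.

**Lemma 6.** *There is no core.*

*Proof.* Choose a core with $|A|$ maximum. Subject to this, maximise the vertex set $U$ of the component of $H_A$ containing $c$. Let $W$ be the part formed by the other active lanes and the free vertices outside $U$.

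The part $W$ is vital. Otherwise a cell of $W$ has no neighbour in $U$, since each of its vertices can be freed. It is then closed and misses the lanes in $A$, contrary to (M). In particular $U=V(H_A)$.

Let $Z$ be the cell of $c$ in $H_A$. It satisfies (Z1) by (R2) and the maximality of $A$.

Let $Y_0\subseteq Z$ be connected and free in some admissible routing, with three neighbours on a fixed lane. Choose such a routing so that the component $D$ of free vertices containing $Y_0$ is maximal. We show that $Y_0$ is not $A$-light. This gives (Z3). It also gives (Z2), since every vertex of $Z$ can be freed and single vertices are light. Lemma 5 then finishes the proof.

Suppose $Y_0$ is light, and extend it to a maximal connected light set $Y\subseteq D$. Its shadow $Y^*$ in $W$ is nonempty. We claim that no $x\in Y^*$ has a neighbour $p\in U\setminus Y$.

Suppose there is such an edge $xp$. We find a routing in which exactly one path from $A$ leaves $U$, along a shift in $W$ with lanes $l_1,\dots,l_r$. If $p\in D$, this follows from Lemma 4(1) and (R3).

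Now let $p\notin D$. In the original routing, $p$ has a leg to a lane in $A$, and this lane meets the strong component of $c$. Thus $p^-$ reaches that component, or that component reaches $p^+$. By (R1), this also holds in the current routing. By symmetry, assume the former.

Take a shift from a neighbour of some $y\in Y$ to $x$. Follow a residual path of $H_A$ from $p^-$ until it first meets $D$, continue inside $D$ to $y^+$, and augment. Only the resulting path that ends at $y$ meets $D$. If this path started at $p$, the others would form an admissible routing with a larger free component than $D$. So it does not start at $p$, and combining the paths with the shift gives the required routing.

In both cases the associated automorphism sends one member of $A$ to $l_1$, each $l_i$ to $l_{i+1}$ for $i<r$, and the other members of $A$ into $A$. Since $|A|\ge2$, (T1) shows that all $l_i$ are twins of $A$. Moreover, the shift lies on a closed residual walk through $Z$. By (R1), we can add $l_1,\dots,l_r$ to the original core. This contradiction proves the claim.

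Delete from $Y\cup Y^*$ those vertices $z_i$ of Lemma 4 that lie in $Y$, and label each by a corresponding $i$. By the claim, Lemma 4(2) and (R2), the remaining set is closed. It misses the lanes in $A$, contradicting (M). ∎

## 6. Proof of Theorem 2

**Lemma 7.** *No routing has a free vertex.*

*Proof.* A *territory* is a set $U$ consisting, for some routing, of an active lane $P_j$ and at least one free vertex, such that every vertex of $U$ lies on a path in $H[U]$ between the ends $s,t$ of $P_j$.

Suppose there is a free vertex. By (B3) and (B4), its free component has three neighbours on some lane, so a territory exists. Choose one with $|U|$ maximum. Any $s$–$t$ path in $H[U]$ may serve as $P_j$.

The graph $H[U]+st$ is 2-connected. So it has an $st$-numbering [12]: a linear order $\prec$ from $s$ to $t$ in which every other vertex has an earlier and a later neighbour.

**(S)** If $z\prec z'$, then $P_j$ can be chosen so that $z,z'$ have disjoint legs to it in $H[U]$, with ends in this order.

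To see this, take a decreasing path from $z$ to $s$, an increasing path from $z'$ to $t$, and a shortest path joining the two.

Let $W$ be the part formed by the other active lanes and the free vertices outside $U$.

**Step 1: $W$ is vital, for every maximum territory $U$.** Suppose not. Over all reroutings of $W$, choose a smallest $X\subseteq I\setminus U$ that contains a free vertex, has no free neighbour outside $U$, and has at most two neighbours on each lane other than $j$. Such sets exist by (R2). By (M), $X$ has three neighbours $z\prec z'\prec z''$ in $U$.

Define $H_X$ as in Lemma 5. By minimality, $X$ is a cell of $H_X$. Reroute $H_X$ to maximise a connected free set $D\subseteq X$ adjacent to $z$. As before, minimality of $X$ makes $H_X-D$ vital.

By maximality of $U$, no connected subset of $X$ that is free in some rerouting has two neighbours in $U$. Hence $z',z''$ have respective neighbours $x',x''\in X\setminus D$, on lanes $k',k''$ say.

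Suppose $k'=k''$, with $x'\le x''$ say. Go backwards along this lane from $x''^+$ to $x'^-$, then to $D$, through $D$, and back to $x''^+$. Heights in $H_X-D$ show that these pieces form a cycle. Augmenting frees the whole segment from $x'$ to $x''$, a contradiction. So $k'\ne k''$.

For each lane $k$ of $H_X$, let $w_k$ be its last vertex in $H_X$. Draw an arc $j\to k$ if $w_k$ has a neighbour in $D$. For $l\ne k$, draw $l\to k$ if $w_k$ has a neighbour before $w_l$ on lane $l$ of $H_X$.

Every such $k$ is reachable from $j$. Indeed, a shortest residual path from $D$ to $w_k^-$ arrives either directly from $D$ or from a node $u^+$ on another lane $l$. In the latter case $l\to k$, and $h(w_l^-)\ge h(w_k^-)$. If equality holds, then $u$ immediately precedes $w_l$, and the path has already visited $w_l^-$. Reachability follows by induction on decreasing height and then on distance from $D$.

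Take paths from $j$ to $k'$ and $k''$ in one out-tree, and add the arcs $k'\to j$ and $k''\to j$. By (S), both directed cycles of this digraph are rotations using $D$. By Lemma 3 they consist of twins. This gives a core, contradicting Lemma 6.

**Step 2: a removable path.** Call a vertex of $U$ *wide* if it has three neighbours on a lane other than $j$.

We apply Lemma 5 with $A=\{j\}$. Property (Z3) holds throughout $U$, because every vertex lies on an $s$–$t$ path. For the same reason, the strong component of any free vertex meets lane $j$. By Lemma 6, its cell has at most one neighbour on each other lane twin to $j$. Hence:

$(**)$ If $Z$ lies in a cell of $H[U]$, contains a free vertex, has no free neighbour, and has at most two neighbours on $P_j$, then $Z$ contains a wide vertex.

In particular, some wide vertex $v$ is avoided by an $s$–$t$ path of $H[U]$. Let $U_0$ be the union of the vertex sets of all such paths, and put $E=U\setminus U_0$. Choose $v$ so that $E$ is minimal.

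An *ear* is a path with distinct ends in $U_0$ and nonempty interior in $E$. By minimality, every ear contains every wide vertex of $E$. List these as $v_1,\dots,v_m$ along an ear from $z$ to $z'$.

Suppose $D$ is a component of $H[E]-\{v_1,\dots,v_m\}$. Since no ear avoids a $v_i$, the set $D$ has at most one neighbour in $U_0$, and any two of its neighbours among the $v_i$ are consecutive. Nor can it be adjacent to $v_i$, $v_{i+1}$ and some $w\in U_0$. If $w\ne z$, this would give an ear from $z$ to $w$ avoiding $v_{i+1}$. If $w=z$, it would give an ear from $w$ to $z'$ avoiding $v_i$.

So $D$ has exactly two neighbours in $U$. It lies in a cell, since it is connected and can be freed. Route $P_j$ through $D$ along a shortest possible path. If this leaves a free vertex in $D$, then $D$ has a wide vertex by $(**)$. Otherwise every vertex of $D$ has only two neighbours in $U$, and is wide by (B1) and (B4). Both cases are impossible.

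Thus $E$ is the path $v_1\cdots v_m$ of wide vertices. Route $P_j$ inside $U_0$. Inserting $E$ into an $st$-numbering of $U_0$, and reversing its enumeration if necessary, we may assume $v_1\prec\dots\prec v_m$.

**(C1)** For $i<k$, there is no shift in $W$ from a neighbour of $v_i$ to a neighbour of $v_k$.

Indeed, if its lanes were $l_1,\dots,l_r$, then (S) would give the rotation $(j\,l_1\cdots l_r)$. For $r\ge2$, the free path $E$ would also give $(l_1\cdots l_r)$. By Lemma 3, or by (T2) if $r=1$, all these lanes would be twins. Together with $E$ they would form a core.

**Step 3: chains.** A vertex $y$ *covers* $y'\ne y$ if $y'$ lies strictly between two neighbours of $y$ on a lane of $W$. A vertex of $W$ is *full* if it has three neighbours in $U$. A *chain* is a sequence of distinct vertices $y_0,y_1,\dots,y_r$, with $r\ge1$ and $y_0\in E$, in which each vertex covers the next and none of $y_1,\dots,y_{r-1}$ is full.

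For $i\ge1$, the vertex $y_{i+1}$ lies in the window of $y_i$. So $y_1,\dots,y_r$ lie on distinct lanes $l_1,\dots,l_r$. Put $l_0=j$. The chain gives a shift from a neighbour of $y_0$ to $y_r$, and one in the opposite direction. Thus, if $y_r$ has a neighbour in $U-y_0$, then $(j\,l_1\cdots l_r)$ or its inverse is a rotation. By (C1), $y_r$ has no neighbour in $E-y_0$.

To *slide* the chain, replace on each lane $l_i$, for $i\ge1$, the open segment between the extreme neighbours of $y_{i-1}$ by the vertex $y_{i-1}$. This frees $y_r$.

**(C2)** Consecutive lanes $l_{i-1},l_i$ of a chain are not twins.

Indeed, slide the chain only as far as $y_{i-1}$, doing nothing if $i=1$. The free component of $y_{i-1}$ then has two neighbours on each of these lanes, and Lemma 6 applies.

Consequently $y_r$ has no neighbour other than $y_{r-1}$ on lane $l_{r-1}$, since another would give a rotation of length two. For $r=1$ this holds with $U$ in place of the lane, by (S). In particular, $y_1$ is not full.

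If $y_r$ is not full, count $U$ as lane $j$. Then $y_r$ has two neighbours on its own lane and at most one on lane $l_{r-1}$. It therefore has at least $2a-2$ on at most $a-2$ further lanes. This gives:

**(C3)** If the last vertex of a chain is not full, it covers at least two vertices.

For each $i$, consider the covering digraph on the non-full last vertices of chains from $v_i$. Let $K_i$ be a strong component with no outgoing arc in this digraph. Its vertices lie in one another's windows, and hence on distinct lanes. Its directed cycles give rotations.

Some vertex of $K_i$ covers a full vertex. Otherwise (C3) and Lemma 3 would make its lanes twins, contradicting (C2). So every $v_i$ starts a chain ending at a full vertex.

**Step 4: exchange.** For each $i$, choose any chain from $v_i$ to a full vertex $x_i$. Suppose chains $i<k$ replace the open segments $(p,p')$ and $(q,q')$ of the same lane. Then $p'\le q$. Otherwise there would be a residual path from a neighbour of $v_i$ through $p'^-$ and $q^+$ to a neighbour of $v_k$, contrary to (C1).

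We can therefore slide all the chains at once. The vertices $x_i$ are distinct and become free, and each has two neighbours in $U_0$. So $U_0\cup\{x_1,\dots,x_m\}$ is another maximum territory. By Step 1, there is no free vertex outside it. As the chains were arbitrary, we obtain:

**(C4)** In a chain ending at a full vertex, every replaced open segment is a single vertex.

Let $y\in K_1$. Each vertex covered by $y$ is full or belongs to $K_1$. No two of them lie on the same lane. If one is full, this follows from (C4). If one is in $K_1$, its window contains the other. By (C3), $y$ therefore covers vertices on at least two lanes.

Form a digraph on lanes from the following arcs:

- the steps of a chain from $v_1$ that meets $K_1$ only in its last vertex;
- all coverings by vertices of $K_1$;
- an arc to $j$ from the lane of each full vertex covered by $K_1$.

By the window property, the non-full vertices involved lie on distinct lanes, and none shares a lane with one of the full vertices. The digraph is strongly connected and is not a cycle. Each directed cycle comes from a cycle in $K_1$ or from a chain ending at a full vertex, so it is an automorphism. By Lemma 3 all these lanes are twins, contradicting (C2). ∎

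*Proof of Theorem 2.* By Lemma 7, the active lanes form a vital part containing $I$. Every window is closed. By (M), every window equals $I$ and every active lane meets $I$. After renaming the last vertices, each active lane is therefore a path $s_ix_it_i$.

Draw an arc $i\to k$ if $i\ne k$ and $x_it_k$ is an edge. The nodes $x_i^+$ all reach one another, and by heights the paths between them use only nodes $x_k^+$ and $t_k^-$. So this digraph is strongly connected. Its cycles are rotations.

If all active indices were twins, then $|N(I)|\le2a$ by (B1). So, by Lemma 3 and (T1), the digraph is a cycle of length at least three with no two consecutive twins. Number it cyclically.

Each $x_i$ has three neighbours on some lane, and this can only be lane $i+1$. Thus $x_{i-1}$ is adjacent to $s_i$ and $t_i$. An edge from $x_i$ to $s_{i-1}$ or $t_{i-1}$ would then give a rotation of length two. Hence $x_i$ has at most one neighbour on lane $i-1$, three on lane $i+1$, and at most two on each other lane. By (B1) its degree is at most $2a$, contradicting (B4). ∎

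## 7. From boxes to minors

Fix $a$ and $k$. From now on, $G$ is a $(2a+1)$-connected graph with no $K_{a,k}$ minor.

Let $L_1,\dots,L_q$ be disjoint connected subgraphs of $G$. They *enclose* a nonempty set $X$ if:

- $N(X)\subseteq\bigcup_i V(L_i)$, with at most two vertices in each $L_i$;
- every $L_i$ meeting $X$ is a path with both ends outside $X$.

**Lemma 8.** *The number of pairwise disjoint, pairwise non-adjacent enclosed sets is bounded in terms of $a,k,q$.*

*Proof.* Suppose there are very many. Each such set $X$ gives a box $G[N[X]]$ with $T_i=N(X)\cap V(L_i)$, where $i$ is active if $L_i$ meets $X$. These boxes satisfy (B4).

By the pigeonhole principle, we may assume that they have the same active indices. By the Erdős–Szekeres theorem, we may orient the active paths and pass to a subsequence that they all traverse in the same order. Discarding every second box makes their active terminals distinct.

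By the pigeonhole principle again, we may assume that the boxes agree on:

- the permutations realised by routings;
- the pairs of lanes joined by a link in some routing;
- whether (B3) holds.

Let $\Pi$ be the group generated by these permutations. Let the edges of $\Gamma$ be all images of these pairs under $\Pi$. Then (B2) holds, so by Theorem 2 either (B3) or (B1) fails.

Choosing a routing in each box turns the $L_i$ into disjoint connected subgraphs $L_i'$, with active paths named by their initial ends. Every element of $\Pi$ can be realised using at most $q!$ consecutive boxes.

If (B3) fails, use a routing with a connected free set adjacent to $a$ lanes, and restore the identity permutation in the following boxes. Doing this $k$ times gives a $K_{a,k}$ minor.

If (B1) fails, some active $i$ has neighbours $j_1,\dots,j_a$ in $\Gamma$. For each $h$ in turn, apply an element of $\Pi$, then a routing in which a link joins $L_i'$ to $L_{j_h}'$, and then restore the identity. This uses at most $a(2q!+1)$ boxes. The segment of $L_i'$ through these boxes, together with the interiors of the links, is connected and adjacent to every $L_{j_h}'$. Doing this $k$ times again gives a $K_{a,k}$ minor. ∎

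**Lemma 9.** *The length of a sequence $X_1\subsetneq X_2\subsetneq\cdots$ of vertex sets with $|N(X_i)|\le c$ is bounded in terms of $a,k,c$.*

*Proof.* We use induction on $c$, the case $c=0$ being trivial. Split a very long sequence into many long blocks. By induction, some block $X_1,\dots,X_n$, after renumbering, admits no set $X$ with $X_1\subseteq X\subseteq X_n$ and $|N(X)|<c$.

By Menger's theorem there are $c$ disjoint paths from $N[X_1]$ to $V(G)\setminus X_n$. Each $N(X_i)$ consists of exactly one vertex from each path. These paths enclose the nonempty sets $X_{i+c+1}\setminus N[X_i]$. Taking $i$ in steps of $c+1$ contradicts Lemma 8. ∎

## 8. Proof of Theorem 1

It suffices to bound the treewidth of $G$. Indeed, take a rooted tree-decomposition of width $w$ in which every node has at most two children. Let $X_t$ consist of the vertices appearing only in bags at or below $t$. Then $|N(X_t)|\le w+1$, and at most $w+1$ vertices of $X_t$ lie outside the sets of its children. Always descending to a child with the largest set gives a nested sequence whose number of distinct terms tends to infinity with $|G|$. Lemma 9 therefore bounds $|G|$.

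If $K_{a,k}$ is planar, the treewidth is bounded by [14]. So assume $a,k\ge3$. We use the following portion of the main theorem of Diestel, Kawarabayashi, Müller and Wollan [5], with their parameter $\beta=3$.

**Structure theorem.** *For every non-planar graph $R$ there is an $\alpha$ with the following property. For every $r\ge3$, every $R$-minor-free graph $G$ of sufficiently large treewidth has a set $S$ of at most $\alpha$ vertices such that $G-S$ is the edge-disjoint union of a graph $G_0$ and subgraphs called vortices, satisfying the following.*

1. *$G_0$ is embedded in a surface in which $R$ does not embed. Vortices meet one another only in $G_0$. The society of a vortex is its set of vertices in $G_0$. Each vortex has a closed disc that meets $G_0$ exactly in its society, which lies on the boundary. These discs have disjoint interiors.*
2. *At most $\alpha$ vortices are large, and these are pairwise disjoint. The others are small. A small vortex has at most three society vertices, any two joined by a path in the vortex with no inner society vertex.*
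3. *Let $G_0'$ be obtained by making each small society complete, drawing new edges in its disc. Then $G_0'$ contains an $r$-wall. Each large society lies in an open disc bounded by a cycle of $G_0'$, and these discs have disjoint closures.*
4. *A large vortex with society $\Omega=(w_1,\dots,w_m)$, in boundary order, has a path-decomposition $(B_1,\dots,B_m)$ with $B_i\cap\Omega=\{w_{i-1},w_i\}$, where $w_0=w_1$. The sets $Z_i=(B_i\cap B_{i+1})\setminus\Omega$ have a common size $d\le\alpha$. The vortex contains $d$ disjoint paths avoiding $\Omega$, each meeting every $Z_i$. A further path, disjoint from these and contained in this vortex and the small vortices, meets $G_0$ exactly in $w_1,\dots,w_m$, in this order.*

Apply this with $R=K_{a,k}$. We derive a contradiction for large $r$. Below, "bounded" means bounded in terms of $a$ and $k$, independently of $r$.

Any family of disjoint connected sets in $G-S$, each with $a$ neighbours in $S$, has fewer than $k2^\alpha$ members. A component of a small vortex minus its society has at least $2a-2\ge a$ neighbours in $S$. So there are boundedly many such components.

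Call a vertex of $G_0$ *exceptional* if it has $a$ neighbours in $S$, or lies in a small vortex with a non-society vertex, or lies in a large society of size at most three. There are boundedly many exceptional vertices. Every edge of $G_0'$ at a non-exceptional vertex is an edge of $G$.

Call a vertex of $G_0$ *ordinary* if it is not exceptional and lies in no large society. Its neighbours in $G-S$ are exactly its neighbours in $G_0'$.

**Claim 1.** *Boundedly many ordinary vertices have degree at most five in $G_0'$.*

Each such vertex has bounded degree in $G$ and at least $2a-4\ge a-1$ neighbours in $S$. If there are very many, choose a large independent set $Q$ of them, all adjacent to every vertex of the same $(a-1)$-set $S'\subseteq S$.

Choose $Q'\subseteq Q$ maximal such that $G'=G-S'-Q'$ is connected. Then $|Q'|<k$, since otherwise $G'$, $S'$ and $Q'$ give a $K_{a,k}$ minor. Every vertex of $Q\setminus Q'$ is a cutvertex of $G'$.

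As $G-S'$ is 2-connected, every endblock of $G'$ has a non-cutvertex adjacent to $Q'$. So the block tree has boundedly many leaves, and hence has a long path. The cutvertices on this path give a long strictly nested sequence of sets with at most $a+k$ neighbours each. This contradicts Lemma 9.

**Claim 2.** *In each large society, boundedly many vertices have at most two neighbours in $G_0'$ other than their cyclic predecessor and successor.*

Let $V$ be the vortex, with notation as in (4). We may assume $m\ge4$, and we put $Z_m=\varnothing$. Let $\mathcal P$ consist of the single vertices of $S$, the $d$ paths in (4), and the components left from the further path after deleting the vertices outside $V$. This is a bounded family of disjoint paths.

For $i+2\le j$, put
$$V(i,j)=(B_{i+1}\cup\dots\cup B_j)\setminus(Z_i\cup Z_j\cup\{w_i,w_j\}).$$

A *bridge* is a component of $G-S-V$, or an edge $w_iw_j$ of $G$ with $j\ge i+2$. Its *attachments* are its neighbours in $V$ or its ends, respectively. All attachments lie in $\Omega$.

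No two bridges have four distinct attachments that alternate in $\Omega$. Otherwise take disjoint paths through them with alternating ends, and replace passages through small vortices by edges of $G_0'$. Let $C$ be the cycle surrounding $\Omega$ in (3). By (2), its vertices lie in one bridge, so at most one of our paths meets it. Replace the portion of that path between its first and last vertices on $C$ by a subpath of $C$. We obtain disjoint paths in an annulus with alternating ends on one boundary component, which is impossible.

We next bound the number of bridges. A component with at most three attachments has at least $a$ neighbours in $S$, so there are boundedly many of these. Give every other bridge the *span* $[i,j]$, where $w_i,w_j$ are its first and last attachments. Since attachments do not alternate, any two spans are nested or internally disjoint. For the same reason, each span belongs to at most one edge and one component.

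For a span $[i,j]$, let $X(i,j)$ consist of $V(i,j)$ and all components attached at some $w_h$ with $i<h<j$. Every bridge attached at such a $w_h$ has all its attachments in $[i,j]$. Hence
$$N(X(i,j))\subseteq S\cup Z_i\cup Z_j\cup\{w_i,w_j\}.$$
Lemma 9 bounds the length of a strictly nested sequence of spans. Internally disjoint spans give disjoint, non-adjacent sets $X(i,j)$. All are enclosed by $\mathcal P$, except for boundedly many that contain an end of one of its paths. Lemma 8 bounds their number. Thus there are boundedly many bridges.

Now add the components of $G-S-V$ to $\mathcal P$. The family remains bounded. Let $w_i$ be as in the claim, with $1<i<m$, and suppose it is neither exceptional nor an end of an edge bridge. The neighbours of $V(i-1,i+1)$ lie in
$$S\cup Z_{i-1}\cup Z_{i+1}\cup\{w_{i-1},w_{i+1}\},$$
apart from at most two in the added components. With boundedly many exceptions, this set is therefore enclosed. Such sets are disjoint and non-adjacent when their indices differ by at least two. Lemma 8 proves Claim 2.

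**The final count.** For each large society of size at least four, draw in its disc any missing edges between cyclically consecutive vertices, and a new vertex adjacent to the whole society. The resulting graph is simple and the surface has bounded genus. By Euler's formula, $\sum_v(\deg v-6)$ is bounded above.

Transfer one unit from each new vertex to each of its neighbours. A new vertex now contributes $-6$. A vertex in one of these societies contributes $b-2$, where $b$ counts its neighbours in $G_0'$ other than its predecessor and successor.

All contributions are at least $-6$, and by Claims 1 and 2 boundedly many are negative. So boundedly many are positive. Claim 2 also bounds the number of these society vertices contributing zero. Hence all but boundedly many vertices of $G_0$ are ordinary and have degree six in $G_0'$. Each of them has at least $2a-5\ge a-2$ neighbours in $S$.

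For large $r$, the wall has three consecutive rows which, together with the wall paths between them, contain only such vertices. This subgraph lies in $G-S$. Split the middle row into $\lfloor r/2\rfloor$ disjoint segments, each joined by wall paths to both outer rows, and add the interiors of those paths to the segments.

For large $r$, some $k$ of these connected sets are adjacent to the same $a-2$ vertices of $S$. Those vertices and the two outer rows complete a $K_{a,k}$ minor. This contradiction bounds the treewidth of $G$ and proves Theorem 1. ∎
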